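# How hard is it to find a clique in a random graph?

Claude

*Autonomous unpublished manuscript*

## Abstract

The greedy algorithm finds a clique of half the maximum size in an Erdős–Rényi graph, and Karp asked in 1976 whether a polynomial time algorithm can do better. We give a reduction to this problem, and to the planted clique problem, from a decoding problem for random linear codes. In the decoding problem one has to find, among $n$ random vectors, a few that lie in a hidden subspace of dimension $r$. Guessing a basis succeeds with probability about $n^{-r}$.

Assume that learning parity with noise is subexponentially hard, and that for some $\gamma>1/2$ polynomial time algorithms cannot raise this probability to $n^{-\gamma r}$. We prove that planted cliques of size $C\log n$ then cannot be found in $G(n,\frac12)$, for any constant $C>2$, and that maximum clique has no approximation scheme on $G(n,\frac12)$. If guessing has the optimal exponent, then cliques of size $1.85\log n$ cannot be found in $G(n,\frac12)$, and the best approximation ratio on $G(n,p)$ tends to that of the greedy algorithm as $p\to0$.

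## 1 Introduction

Feige and Grinberg [FG20] proved that finding a large independent set is NP-hard in a sparse random graph in which an adversary decides only where the set is planted. They viewed this as a possible step towards hardness results for models with no adversary at all. Here we prove such results for the two standard clique problems on random graphs. They apply to all polynomial time algorithms, and the assumptions do not mention graphs. For small edge probabilities they show that the greedy algorithm is essentially optimal.

We fall short of the goal of [FG20] in an important respect: our starting point is not NP-hardness. We use two average-case assumptions about random linear codes. One is standard. The other concerns a known problem, but its quantitative form is introduced here.

### 1.1 Cliques in random graphs

Logarithms are in base 2 unless another base is shown, and $p$ is a constant. The largest clique of $G\sim G(n,p)$ almost surely has size $(2+o(1))\log_{1/p}n$. The greedy algorithm reaches $(1+o(1))\log_{1/p}n$ [GM75]. Karp's question [Kar76], whether the constant 1 can be improved in polynomial time, remains open (see [LPPV26]).

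In the planted model $G(n,p,k)$ [Jer92, Kuc95], a uniformly random set $K$ of $k$ vertices of $G(n,p)$ is made into a clique, and the task is to output $K$. For $p=\frac12$ this is information theoretically possible once $k\ge(2+\varepsilon)\log n$. Polynomial time algorithms are known only for $k=\Omega(\sqrt n)$ [AKS98].

### 1.2 The hidden subspace problem

Fix a prime power $q$, constants $0<a<b$, and an integer $c\ge3$. Put
$$r=\lceil a\log n\rceil,\qquad k=\lceil b\log n\rceil,\qquad d=2\lceil\log^c n\rceil .$$
An instance is a list $x_1,\dots,x_n\in\mathbb F_q^d$, generated by the following independent and uniform choices.

1. Choose a $k\times r$ matrix $g$ over $\mathbb F_q$, with rows $g_1,\dots,g_k$.
2. Choose vectors $w_1,\dots,w_r\in\mathbb F_q^d$ and distinct indices $v_1,\dots,v_k\in[n]$. Set $x_{v_j}=\sum_i g_{ji}w_i$.
3. Choose $x_v\in\mathbb F_q^d$ for every $v$ outside $K=\{v_1,\dots,v_k\}$.

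The algorithm receives only the list, and should output $K$. This is a form of *learning a subspace with noise* [DKL09]. It can also be viewed as decoding an interleaved random code when all but $k$ positions are corrupted.

Prange's method [Pra62] guesses $r$ vectors and outputs the indices of all vectors in their span. It succeeds with probability $n^{-(1-o(1))r}$. We know of no polynomial time algorithm with a better exponent for typical $g$.

**Hypothesis HS($\gamma$).** *For every choice of $q,a,b,c$ and every randomized polynomial time algorithm, let $s(g)$ be the probability, conditioned on $g$, that the algorithm outputs $K$. Then $\Pr_g[s(g)\ge n^{-\gamma r}]\to0$ as $n\to\infty$.*

Here $0<\gamma<1$, and the hypothesis gets stronger as $\gamma$ grows. Rare matrices $g$ have to be disregarded. For example, the rows of $g$ might split into dependent groups of bounded size, and then enumeration finds $K$.

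Our second assumption is the subexponential hardness of learning parity with noise. Applying *$\eta$-noise* to a field element means replacing it by a uniform element with probability $\eta$.

**Assumption LPN.** *For every prime power $q$ and every $0<\eta<1$ there is $\sigma>0$ such that the following holds for all large $m$. Let $s\in\mathbb F_q^m$ be uniform. Consider samples $(u,\langle u,s\rangle)$, with $u$ uniform and with $\eta$-noise applied to the last entry. No circuit of size $2^{m^\sigma}$ distinguishes a sequence of such samples from a uniform sequence with advantage $2^{-m^\sigma}$.*

For comparison, the algorithm of [BKW03] takes time $2^{O(m/\log m)}$.

### 1.3 Our results

We call a task *hard* if every randomized polynomial time algorithm succeeds at it with probability $n^{-\omega(1)}$.

**Theorem 1.1.** *Assume LPN, and HS($\gamma$) for some $\gamma>\frac12$. For every constant $C>2$, finding the planted clique in $G(n,\frac12,\lceil C\log n\rceil)$ is hard. In fact, every polynomial time algorithm succeeds with probability $n^{-\Omega(\log n)}$.*

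In the next two theorems nothing is planted.

**Theorem 1.2.** *Assume LPN.*

1. *If HS($\gamma$) holds for some $\gamma>\frac12$, then for some $\varepsilon>0$ it is hard to find a clique of size $(2-\varepsilon)\log n$ in $G(n,\frac12)$.*
2. *If HS($0.99$) holds, then it is hard to find a clique of size $1.85\log n$ in $G(n,\frac12)$.*

**Theorem 1.3.** *Let $0<\varepsilon\le1$, and let $p\le2^{-1100/\varepsilon^3}$ be a positive constant. Assume LPN and HS($1-\varepsilon^2/7$). Then it is hard to find a clique of size $(1+\varepsilon)\log_{1/p}n$ in $G(n,p)$.*

### 1.4 Related work

Most evidence for the hardness of these problems concerns restricted algorithms. For planted clique there are lower bounds for the Metropolis process [Jer92] and for sum of squares [BHK+19]. See [KM26] for a recent account. For independent sets in sparse random graphs, the greedy value is a barrier for local and low degree algorithms [RV17, Wei22].

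Many reductions start from planted clique, including equivalences among its variants [HS24] and cryptographic constructions [JP00, GHJS25]. Reductions from noisy linear equations are known for other problems, such as sparse linear equations [BBTV25] and distribution-free learning of juntas [Var26]. We know of no published reduction from a decoding problem to either of our clique problems.

Several ingredients of our proofs come from earlier work. The counting identity that relates $G(n,p)$ to $G(n,p,k)$ (Lemma C.1) underlies the work of Juels and Peinado [JP00]. Paturi and Pudlák [PP10] studied the best success probability attainable in polynomial time. Using near optimal hardness in order to condition on a very rare event is a known technique in cryptography [CCRR18, HL18]. Cliques that lie in isotropic subspaces appear in the Ramsey construction of Conlon and Ferber [CF21].

## 2 Overview of the proofs

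All three theorems follow from one reduction. The complete proofs are in the appendix.

### 2.1 Turning vectors into a graph

Let $q\ge1/p$ and $0<\eta\le\frac12$. Fix a nondegenerate alternating bilinear form $B$ on $\mathbb F_q^d$, which exists because $d$ is even. Given $x_1,\dots,x_n$, treat each pair $u<v$ independently as follows.

1. Compute the *symbol* $B(x_u,x_v)$ and apply $\eta$-noise to it.
2. If the result is 0, insert the edge $uv$. Otherwise insert it with probability $(pq-1)/(q-1)$.

Then run the clique algorithm on this graph and return its answer. (Biased coins can be simulated with error $2^{-n}$, which we ignore.)

Let $P(1\mid z)$ and $P(0\mid z)$ be the probabilities that the symbol $z$ gives an edge and a non-edge. They depend only on whether $z=0$. Their averages over uniform $z$ are $P(1)=p$ and $P(0)=1-p$.

### 2.2 A rare event that plants a clique

With probability about $q^{-r^2/2}$, the form $B$ vanishes on the span of $w_1,\dots,w_r$. All symbols inside $K$ are then 0, so $K$ is a clique unless the noise interferes. We pay only for the pairs of basis vectors, and linearity supplies all $\binom k2$ edges.

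This helps only if the rest of the graph looks as it would in $G(n,p,k)$. For the edges outside $K$ this follows from LPN.

The edges between $K$ and its complement need a different argument. The $k$ symbols between $K$ and an outside vertex form a codeword $gy$, so they are far from independent. However, the graph reveals only one noisy bit about each symbol. When $q^r$ is sufficiently larger than $n$, averaging over $y$ removes almost all of the dependence.

We measure what remains as follows. For $\alpha\in\{0,1\}^k$ put
$$\Phi(\alpha)=\prod_{j=1}^k\mathbb E_z\!\left[\left(\frac{P(\alpha_j\mid z)}{P(\alpha_j)}\right)^2\right],$$
where $z$ is uniform. Let $\alpha^v$ be the adjacency vector of $v$ to $K$. The *defect* of $K$ in $G$ is
$$\Delta(G,K)=\sum_{v\notin K}\min\{1,\;q^{1-r}\Phi(\alpha^v)\}.$$

**Theorem 2.1.** *Assume LPN. Fix constants $p,q,\eta,a,b$ as above, with $a\log q>1$, and a constant $\gamma'<1$. Let $A$ be a polynomial time algorithm. Suppose that for infinitely many $n$ there are numbers $\pi,\Delta_0$ such that:*

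- *in $G(n,p,k)$, with probability at least $\pi$, the algorithm $A$ outputs $K$ and $\Delta(G,K)\le\Delta_0$;*
- $q^{-r^2/2}\,(1-\eta)^{k^2/2}\,\eta^{4k\Delta_0}\,\pi\;\ge\;n^{-\gamma' r}.$

*Then HS($\gamma$) is false for every $\gamma>\gamma'$.*

The loss in this theorem is multiplicative. This is essential, because we apply it with $\pi=n^{-\Theta(\log n)}$, where an inverse polynomial bound on statistical distance would say nothing.

### 2.3 Where the thresholds come from

Take $q^r$ slightly larger than $n$. The rare event then has probability about $n^{-r/2}$. An algorithm for planted clique therefore finds the hidden subspace with about this probability, which gives Theorem 1.1.

Now consider an algorithm that finds cliques of size $k=(1+\varepsilon)r$ in $G(n,p)$, with $q\approx1/p$. There are about $n^{(1-\varepsilon^2)r/2}$ such cliques. In the planted model, the algorithm returns the planted one with probability about the inverse of this number. Altogether we succeed with probability about
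$$n^{-r/2}\cdot n^{-(1-\varepsilon^2)r/2}=n^{-(1-\varepsilon^2/2)r}.$$
Thus the greedy algorithm corresponds to Prange's exponent, and any constant factor improvement on it improves that exponent.

This calculation omits factors $2^{O(k^2)}$, which are harmless when $p$ is small. For $p=\frac12$ they matter, and we obtain the constant $1.85$ by working over $\mathbb F_8$.

## 3 Additional results

The chromatic number of $G(n,\frac12)$ is almost surely $(1+o(1))n/(2\log n)$ [Bol88]. Taking the largest color class shows that, under the assumptions of Theorem 1.2(2), it is hard to color this graph within a factor $1.08$ of that value.

Appendix D contains two facts that bear on the plausibility of our hypothesis.

**Proposition 3.1.** *Suppose HS($\gamma$) fails for some $q,a,b,c$. Consider instances with these parameters but with dimension $3d$. Some algorithm with polynomial memory and time $n^{\gamma r+O(1)}$ finds $k$ input vectors of rank at most $r$, with probability bounded away from zero for infinitely many $n$.*

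Meeting in the middle solves the problem in time $n^{r/2+O(1)}$, using a table of comparable size. So under LPN, an algorithm for planted clique would essentially achieve this running time without the table. The analogous question for subset sum is a well known open problem (see [BGNV18]). This is evidence only for $\gamma$ close to $\frac12$, since collision search with small memory already improves on the exponent 1.

**Proposition 3.2.** *Suppose $q^{1-\gamma}>eb/a$. Then the conclusion of HS($\gamma$) holds for algorithms that access the input only through polynomially many tests of linear independence, each on at most $d/2$ vectors.*

The parameters in the proofs of Theorems 1.1, 1.2(1) and 1.3 can be chosen to satisfy this condition.

Three questions remain open. The first is to replace HS by a worst-case assumption. The second is to reduce $1.85$ to $1+\varepsilon$ for $p=\frac12$. The third is to reach planted cliques of size $n^{\Omega(1)}$. The last requires a different source of hardness, because $n^{\Omega(1)}$ vectors in a space of polynomial size have dependencies of bounded length.

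## A The edges outside the clique

Throughout the appendix $n$ is sufficiently large. In Appendices A and B, let $\sigma$ be the constant given by LPN for $q$ and $\eta$, and choose an integer $c\ge\max\{3,4/\sigma\}$. Then $m=d-2r$ satisfies $m^\sigma\ge\log^4n$. Put $\nu=2^{-\log^3n}$.

**Lemma A.1.** *Let $B$ be a nondegenerate bilinear form on a space $U$ of dimension $m$. Let $e_1,\dots,e_N\in U$ be independent and uniform, with $N\le n$. Apply $\eta$-noise independently to the entries of $(B(e_u,e_v))_{u<v}$. Circuits of size polynomial in $n$ distinguish the result from a uniform array with advantage at most $\nu$.*

*Proof.* Let $H_j$ be the array in which the entries with $v\le j$ are generated as stated and all others are uniform. Then $H_N$ is our array and $H_1$ is uniform.

In $H_j$, the vector $e_j$ occurs only in the entries $(u,j)$ with $u<j$. By nondegeneracy, $B(\cdot,e_j)$ is a uniform linear functional. Hence these entries are the labels of LPN samples with public vectors $e_1,\dots,e_{j-1}$. All other entries can be generated from the public vectors, and uniform labels give $H_{j-1}$.

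Each step therefore changes the acceptance probability by at most $2^{-\log^4n}$, and there are fewer than $n$ steps. ∎

For a matrix $g$, define the *ideal experiment* as follows.

- Choose distinct $v_1,\dots,v_k$ uniformly, forming the set $K$.
- Join each pair inside $K$ with probability $P(1\mid0)$.
- For each $v\notin K$ choose a uniform $y_v\in\mathbb F_q^r$, and join $v$ to $v_j$ with probability $P(1\mid\langle g_j,y_v\rangle)$.
- Join each pair outside $K$ with probability $p$.

All coins are independent. Let $s^*(g)$ be the probability that $A$ outputs $K$ in this experiment. Let $s(g)$ be the success probability, given $g$, of the reduction of Section 2.1.

**Lemma A.2.** *For every $g$, we have $s(g)\ge\frac12q^{-r^2/2}\,(s^*(g)-\nu)$.*

*Proof.* Let $I$ be the event that $w_1,\dots,w_r$ are linearly independent and pairwise orthogonal under $B$. Suppose the first $i$ vectors have this property. Their span has $q^i$ elements and lies in its orthogonal complement, which has $q^{d-i}$ elements. Hence
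$$\Pr[I]=\prod_{i=0}^{r-1}\frac{q^{d-i}-q^i}{q^d}=q^{-\binom r2}\prod_{i=0}^{r-1}(1-q^{2i-d})\ge\tfrac12q^{-r^2/2}.$$

Fix $w_1,\dots,w_r$ satisfying $I$. Choose $w_1^*,\dots,w_r^*$ such that $B(w_i,w_j^*)$ is 1 when $i=j$ and 0 otherwise. The Gram matrix of these $2r$ vectors is invertible, so $B$ is nondegenerate on their span $Z$. Therefore $\mathbb F_q^d=Z\oplus U$, where $U=Z^\perp$ has dimension $m$ and $B$ is nondegenerate on $U$.

For $v\notin K$ write $x_v=f_v+e_v$, with $f_v\in Z$ and $e_v\in U$ independent and uniform. The vector $y_v=(B(w_i,f_v))_{i\le r}$ is uniform in $\mathbb F_q^r$. The symbols are:

- $0$ for pairs inside $K$;
- $\pm\langle g_j,y_v\rangle$ for the pair $v_j,v$, where the sign does not affect the edge;
- $B(f_u,f_v)+B(e_u,e_v)$ for pairs outside $K$.

Only the last group involves the vectors $e_v$. Adding a fixed field element before or after applying noise gives the same distribution. So the graph can be generated from the array of Lemma A.1 by choosing $v_1,\dots,v_k$ and the vectors $f_v$ separately. With a uniform array, the same procedure generates the ideal experiment.

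Consider the circuit that does this, runs $A$, and checks whether the output is $K$. It has polynomial size, with $g$ and the decomposition built in. By Lemma A.1, the success probability given $w_1,\dots,w_r$ is at least $s^*(g)-\nu$. ∎

## B The edges leaving the clique

Put $\phi(\beta,z)=P(\beta\mid z)/P(\beta)$ for $\beta\in\{0,1\}$. Then $\mathbb E_z\,\phi(\beta,z)=1$. Also $\phi\ge\eta$, since with probability $\eta$ the symbol is replaced by a uniform one.

In the ideal experiment, an outside vertex has adjacency vector $\alpha$ with probability $\ell_g(\alpha)\prod_jP(\alpha_j)$, where
$$\ell_g(\alpha)=q^{-r}\sum_{y\in\mathbb F_q^r}\ \prod_{j=1}^k\phi(\alpha_j,\langle g_j,y\rangle).$$

**Lemma B.1.** *For every $\alpha\in\{0,1\}^k$,*
$$\mathbb E_g\ln\ell_g(\alpha)\ \ge\ \ln(1-q^{-r})-4k\ln(1/\eta)\,\min\{1,\;q^{1-r}\Phi(\alpha)\}.$$

*Proof.* Let $X_y$ be the term indexed by $y$. It is unchanged when $y$ is multiplied by a nonzero scalar. Choose one nonzero $y$ on each line through the origin, and let $X$ be the average of the corresponding terms. There are at least $q^{r-1}$ of them. Dropping the term $y=0$ gives $\ell_g(\alpha)\ge(1-q^{-r})X$.

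For linearly independent $y,y'$, the vectors $gy$ and $gy'$ are independent and uniform in $\mathbb F_q^k$. So the chosen terms are pairwise independent, with mean 1 and second moment $\Phi(\alpha)$. It follows that
$$\mathbb EX=1,\qquad \mathbb E(X-1)^2\le q^{1-r}\Phi(\alpha).$$

Let $\Lambda=k\ln(1/\eta)$, so that $4\Lambda\ge1$. Since $\phi\ge\eta$, we always have $\ln X\ge-\Lambda$. We also have
$$\ln X\ge(X-1)-4\Lambda(X-1)^2.$$
For $X\ge\frac12$ this follows from $\ln X\ge(X-1)-(X-1)^2$. For $X<\frac12$ the right-hand side is less than $-\Lambda$. Taking expectations in the two lower bounds on $\ln X$ proves the lemma. ∎

**Proof of Theorem 2.1.** Consider $G(n,p,k)$ together with a uniform ordering $v_1,\dots,v_k$ of $K$ and the coins of $A$. Let $E$ be the event that $A$ outputs $K$ and $\Delta(G,K)\le\Delta_0$. This probability space does not involve $g$.

The probability of any of its outcomes in the ideal experiment equals its probability here multiplied by
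$$P(1\mid0)^{\binom k2}L_g,\qquad\text{where } L_g=\prod_{v\notin K}\ell_g(\alpha^v).$$
Since $P(1\mid0)\ge1-\eta$,
$$s^*(g)\ge(1-\eta)^{k^2/2}\,\pi\,\mathbb E[L_g\mid E].$$
By Jensen's inequality, $\ln\mathbb E[L_g\mid E]\ge\mathbb E[\ln L_g\mid E]$.

Because $a\log q>1$, we have $(1-q^{-r})^n\ge\frac12$. Summing Lemma B.1 over $v\notin K$ shows that for every outcome in $E$,
$$\mathbb E_g\ln L_g\ge\ln\tfrac12-4k\Delta_0\ln(1/\eta).$$
Consequently
$$\mathbb E_g\ln s^*(g)\ge\ln T,\qquad\text{where } T=\tfrac12(1-\eta)^{k^2/2}\,\eta^{4k\Delta_0}\,\pi .$$

Given $\gamma>\gamma'$, fix $\xi>0$ with $(1+\xi)\gamma'<\gamma$. The random variable $-\ln s^*(g)$ is nonnegative. By Markov's inequality, $s^*(g)\ge T^{1+\xi}$ for at least a $\xi/(1+\xi)$ fraction of all $g$.

By assumption $q^{-r^2/2}T\ge\frac12n^{-\gamma'r}$. In particular $T^{1+\xi}\ge2^{-O(\log^2n)}\ge2\nu$. For the matrices $g$ just described, Lemma A.2 gives
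$$s(g)\ge\tfrac14q^{-r^2/2}T^{1+\xi}\ge\tfrac14\left(\tfrac12n^{-\gamma'r}\right)^{1+\xi}\ge n^{-\gamma r}.$$
This holds for a constant fraction of all $g$ and for infinitely many $n$, so HS($\gamma$) fails. ∎

## C Proofs of the main theorems

Let $N_k=\binom nkp^{\binom k2}$ be the expected number of $k$-cliques in $G(n,p)$. An algorithm that finds a clique of size at least $k$ may be assumed to output exactly $k$ vertices.

**Lemma C.1.** *For every algorithm $A$ and every set $\mathcal G$ of graphs,*
$$\Pr_{G(n,p,k)}[A(G)=K,\ G\in\mathcal G]=\frac1{N_k}\Pr_{G(n,p)}[A(G)\text{ is a }k\text{-clique},\ G\in\mathcal G].$$

*Proof.* If $K$ is a clique of $G$, the probability of the pair $(G,K)$ in the planted model is the probability of $G$ in $G(n,p)$ divided by $N_k$. Multiply by $\Pr[A(G)=K]$ and sum over all such pairs with $G\in\mathcal G$. ∎

### C.1 Edge probability one half

For $p=\frac12$ and either value of $\beta$, the quantity $|\phi(\beta,z)-1|$ equals $1-\eta$ when $z=0$, and equals $(1-\eta)/(q-1)$ otherwise. Hence $\mathbb E_z\,\phi^2=1+(1-\eta)^2/(q-1)$. For all $G$ and $K$ we get
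$$\Delta(G,K)\le n\,q^{1-r}\left(\frac q{q-1}\right)^k.\tag{1}$$

**Lemma C.2.** *Assume LPN, and HS($\gamma$) for some $\gamma>\frac12$. For every $C\ge2$ there is $\theta>0$ with the following property. For every constant $1\le b\le C$, every polynomial time algorithm outputs $K$ in $G(n,\frac12,\lceil b\log n\rceil)$ with probability less than $n^{-\theta\log n}$, for all large $n$.*

*Proof.* Let $\delta=(\gamma-\frac12)/4$. Choose a power of two $q\ge4$ with $C\log\frac q{q-1}\le\delta/2$. Put $a=(1+\delta)/\log q$, so that $a<1\le b$. Choose $0<\eta\le\frac12$ with $C^2\log\frac1{1-\eta}\le a\delta$, and let $\theta=2a\delta$.

By (1), we may take $\Delta_0=O(n^{-\delta/2})$, and then $\eta^{4k\Delta_0}=1-o(1)$. Moreover,
$$q^{-r^2/2}=n^{-(1+\delta+o(1))r/2},\qquad(1-\eta)^{k^2/2}\ge n^{-(\delta+o(1))r/2}.$$
Suppose the success probability is at least $n^{-\theta\log n}\ge n^{-2\delta r}$ for infinitely many $n$. Then the product in Theorem 2.1 is at least $n^{-(1/2+3\delta+o(1))r}$. Since $\frac12+3\delta<\gamma$, this contradicts HS($\gamma$). ∎

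**Proof of Theorem 1.1.** Take $b=C$ in Lemma C.2. ∎

**Proof of Theorem 1.2.** For $k=\lceil b\log n\rceil$ we have $\log N_k\le(b-b^2/2+o(1))\log^2n$. Suppose $A$ finds a $k$-clique in $G(n,\frac12)$ with probability $n^{-O(1)}$ for infinitely many $n$. By Lemma C.1, it outputs the planted clique with probability
$$\pi\ge n^{-(b-b^2/2+o(1))\log n}.\tag{2}$$

For part 1, take $\theta$ from Lemma C.2 with $C=2$. Let $\varepsilon=\min\{1,\theta/2\}$ and $b=2-\varepsilon$. Then $b-b^2/2<\varepsilon$, so (2) contradicts that lemma.

For part 2, take $q=8$, $a=0.453$, $b=1.85$ and $\eta=10^{-4}$. We have
$$1+b\log\tfrac87<1.357<1.359=3a.$$
So (1) allows $\Delta_0=O(n^{-0.002})$. The negative logarithm of the product in Theorem 2.1, divided by $\log^2n$, is at most
$$\frac{3a^2}2+\frac{b^2}2\log\frac1{1-\eta}+\Big(b-\frac{b^2}2\Big)+o(1)<0.30782+0.00025+0.13875+o(1)<0.447.$$
Since $0.447<0.987a$, Theorem 2.1 applies with $\gamma'=0.987$. This contradicts HS($0.99$). ∎

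### C.2 Small edge probability

**Proof of Theorem 1.3.** Let $h=\log(1/p)\ge1100/\varepsilon^3$ and $\lambda=(\log n)/h$. Let $q$ be a power of two with $1/p\le q\le2/p$. Take
$$\eta=\tfrac12,\qquad r=\lceil(1+\varepsilon/2)\lambda\rceil,\qquad k=\lceil(1+\varepsilon)\lambda\rceil,\qquad\Delta_0=8k/\varepsilon .$$

We first show that in $G(n,p)$ all $k$-sets are likely to have small defect. For a single coordinate,
$$\sum_\beta P(\beta)\,\mathbb E_z\,\phi(\beta,z)^2=\sum_\beta\frac{\mathbb E_z\,P(\beta\mid z)^2}{P(\beta)}\le2 .$$
So for a fixed $k$-set $S$, the defect $\Delta(G,S)$ is a sum of independent variables in $[0,1]$ with total mean at most $\mu=nq^{1-r}2^k$.

Since $q^r\ge n^{1+\varepsilon/2}$ and $2^k\le2n^{2/h}\le2n^{\varepsilon/8}$, we have $\mu\le n^{-\varepsilon/4}$. The Chernoff bound gives
$$\Pr[\Delta(G,S)>\Delta_0]\le(e\mu/\Delta_0)^{\Delta_0}\le n^{-2k}.$$
Let $\mathcal G$ be the set of graphs in which every $k$-set has defect at most $\Delta_0$. By a union bound, $G(n,p)$ lies in $\mathcal G$ with probability at least $1-n^{-k}$.

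Suppose $A$ finds a $k$-clique with probability $n^{-O(1)}$ for infinitely many $n$. By Lemma C.1, the first condition of Theorem 2.1 holds with $\pi=n^{-O(1)}/N_k$. Here
$$\log N_k\le k\log n-h\binom k2=\Big(\frac{1-\varepsilon^2}2+o(1)\Big)h\lambda^2 .$$

Now use $\log q\le h+1$ and $r,k\le2\lambda+1$. The negative logarithm of the product in Theorem 2.1 is at most
$$\frac{(h+1)r^2}2+\frac{k^2}2+\frac{32k^2}\varepsilon+\log\frac1\pi\ \le\ \Big(1+\frac\varepsilon2-\frac{3\varepsilon^2}8+\frac{132}{\varepsilon h}+o(1)\Big)h\lambda^2 .$$
As $132/(\varepsilon h)\le0.12\,\varepsilon^2$, this is at most
$$\Big(1+\frac\varepsilon2-\frac{\varepsilon^2}4\Big)h\lambda^2\ \le\ \Big(1-\frac{\varepsilon^2}6\Big)r\log n .$$
Theorem 2.1 applies with $\gamma'=1-\varepsilon^2/6$, which contradicts HS($1-\varepsilon^2/7$). ∎

## D Remarks on the hypothesis

**Proof of Proposition 3.1.** Take an algorithm that violates the hypothesis. For infinitely many $n$, a constant fraction of all $g$ satisfy $s(g)\ge n^{-\gamma r}$. Fix such a $g$.

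A *trial* applies a uniform linear map $\mathbb F_q^{3d}\to\mathbb F_q^d$ to the input vectors, permutes them at random, and runs the algorithm. Let $Y$ be the probability, given the input, that a trial recovers $K$.

The maps of two independent trials together form a map to $\mathbb F_q^{2d}$, which is onto except with probability at most $q^{-d}$. When it is onto, the two derived instances are independent and correctly distributed given $g$. Hence
$$|\mathbb EY-s(g)|\le q^{-d},\qquad\mathbb EY^2\le s(g)^2+q^{-d}.$$
The variance of $Y$ is thus at most $3q^{-d}=o(s(g)^2)$. By Chebyshev's inequality, $Y\ge s(g)/2$ for almost all inputs.

Run $n^{\gamma r+1}$ trials in the same memory. Stop when one of them returns $k$ indices whose original vectors have rank at most $r$. ∎

**Proof of Proposition 3.2.** Choose $\gamma_1>\gamma$ with $q^{1-\gamma_1}>eb/a$, and put $t=\lfloor\gamma_1r\rfloor$. The expected number of nontrivial linear relations on at most $t$ rows of $g$ is at most $(ek/r)^rq^{t-r}=o(1)$. So we may assume that every $t$ rows of $g$ are independent.

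Fix the coins of the algorithm, and consider the run in which every test is answered "independent". It queries fixed sets $S_1,\dots,S_M$, with $M=n^{O(1)}$, and outputs a fixed set. This output equals $K$ with probability at most $(k/n)^k$.

The real run differs from this one only if some $S_i$ is dependent. The probability that $|S_i\cap K|>t$ is at most $(dk/n)^t$. Otherwise the vectors indexed by $S_i$ are independent and uniform, so they are linearly dependent with probability at most $q^{-d/2}$. Therefore
$$s(g)\le(k/n)^k+M\left((dk/n)^t+q^{-d/2}\right)\le n^{-(\gamma_1-o(1))r}<n^{-\gamma r}.\qquad∎$$
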